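\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}\newcommand{\h}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\fM}{\mathfrak{M}}
\newcommand{\n}{\mathfrak{n}}\newcommand{\eo}{e_{\mathrm{ord}}}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Eis}{Eis}
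\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}

\title[$L$-functions of arithmetic hyperbolic manifolds]{Critical values and $p$-adic $L$-functions of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Asai $L$-function of a Bianchi modular form is the case $m=1$ of the standard $L$-function of a cohomological cusp form $\pi$ on $\SO(2m+1,1)$. For every $m\ge2$, every weight and every $\pi$ of general type, we prove that the Dirichlet twists of the critical values are algebraic multiples of a single period, with the Gauss sums and powers of $2\pi i$ predicted by Deligne and Blasius. (Quadratic twists at $s=1$, where there may be a pole, are excluded.) We also determine the transcendental part of the Fourier coefficients of $\pi$. When $\pi$ and one form occurring in its Fourier expansion are ordinary at $p$, we interpolate the critical values by a meromorphic function on $p$-adic weight space, with the Euler factor of Coates and Perrin-Riou.
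\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Deligne \cite{Del79} and Blasius \cite{Bla97} predict that all Dirichlet twists of the critical values of a motivic $L$-function, of a given sign, are governed by one period. Coates and Perrin-Riou \cite{CPR89} predict that at an ordinary prime these values vary $p$-adically analytically. Most known cases come from Shimura varieties, or from motives whose Hodge numbers are at most one, which can be found in the cohomology of $\GL_n$; see for instance \cite{AG94,DJR20,JST,LW21}.

The Asai motive of a Bianchi modular form is of neither kind: its Hodge numbers are $(1,2,1)$, and the underlying space is a hyperbolic threefold. Ghate \cite{Gha99} nevertheless proved the algebraicity of its critical values, and Loeffler and Williams \cite{LW20} interpolated them $p$-adically using Siegel units. This motive is the first member of an infinite series. Consider orthogonal motives of weight zero and rank $2m+2$ with Hodge types
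\begin{equation}\label{eq:hodge}
 \pm(a_1,-a_1),\ \dots,\ \pm(a_m,-a_m),\ (0,0),\ (0,0),\qquad a_1>\dots>a_m>0.
\end{equation}
Such a motive has critical values exactly when complex conjugation is a scalar on the $(0,0)$ part. It should then correspond to a cusp form on $\SO(2m+1,1)$, that is, to a harmonic form on an arithmetic hyperbolic manifold of dimension $2m+1$. The Hodge type \eqref{eq:hodge} also occurs for the exterior square of $\GL_4$ and, in generic weights, for the adjoint motives of $\mathrm{U}(3)$, $\mathrm{GSp}_4$ and $G_2$.

In this paper we treat the whole series. As far as we know, neither algebraicity nor $p$-adic interpolation was previously available for these cusp forms when $m\ge2$. The closest result is that of Bhagwat and Raghuram \cite{BR}, on ratios of critical values for split orthogonal groups that do have discrete series.

Two obstacles appear as soon as $m\ge2$. The relevant Rankin--Selberg integral is multiplied by a Bessel period, which is expected to be the square root of a central $L$-value and may vanish. Moreover the Eisenstein classes live on hyperbolic $2m$-manifolds, where nothing like a Siegel unit is known. We remove the first obstacle with the Fourier expansion of the cusp form, and we get around the second with Hida theory.

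\subsection{Statement of the main theorems}

Let $m\ge2$, let $V$ be a rational quadratic space of signature $(2m+1,1)$, and let $\pi$ be a cuspidal automorphic representation of $\SO(V)$ contributing to cohomology in degree $m$, with any algebraic coefficients. It determines integers $a_1>\dots>a_m>0$ and a sign $(-1)^\delta$. We assume that $\pi$ is of \emph{general type}: its Satake parameters are those of an isobaric sum of unitary cuspidal representations on $\GL_{2m+2}$. Let $L(\pi,\chi,s)$ be the standard $L$-function twisted by a Dirichlet character $\chi$, with the bad Euler factors removed. Its critical values to the right of the centre are at the pairs $(j,\chi)$ with
\[
 1\le j\le a_m,\qquad \chi(-1)=(-1)^{j+\delta}.
\]
We call these pairs \emph{critical}. We call $(j,\chi)$ \emph{exceptional} if $j=1$ and $\chi^2=1$. Write $G(\chi)$ for the Gauss sum.

\begin{mainthm}\label{thm:A}
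There are a number field $E$ and a period $\Omega_\pi\in\C^\times$ such that, for every non-exceptional critical pair $(j,\chi)$,
\[
 \frac{L(\pi,\chi,j)}{(2\pi i)^{(m+2)j}\,G(\chi)^{m+2}\,\Omega_\pi}\in E(\chi).
\]
\end{mainthm}

There is no regularity condition on the weight, and no non-vanishing hypothesis.

The Fourier coefficients of $\pi$ are indexed by the non-zero vectors $e$ of a definite quadratic space of dimension $2m$. The $e$-th coefficient is an algebraic modular form on the definite group $\SO(2m-1)$ fixing $e$. An \emph{auxiliary form} for $\pi$ is an automorphic representation $\sigma$ of one of these groups which has a generic parameter and pairs non-trivially with the coefficient (Definition \ref{def:aux}). We write $B(v,\varphi)$ for the pairing, where $v\in\pi_f$ and $\varphi\in\sigma_f$. The $L$-function of $\sigma$ is symplectic and has its own period $\Omega_\sigma$ (Theorem \ref{thm:sympl}).

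\begin{mainthm}\label{thm:B}
Auxiliary forms exist. If $\sigma$ is any auxiliary form and $v,\varphi$ are defined over $\overline\Q$, then
\[
 2\pi i\,\Omega_\pi\cdot B(v,\varphi)\in\overline{\Q}\cdot\Omega_\sigma .
\]
\end{mainthm}

Let $\varepsilon_V$ be the discriminant character of $V$. If $\pi$ is ordinary at $p$, let $\mu_1(p),\dots,\mu_m(p)$ be its Satake parameters of valuations $a_1,\dots,a_m$. For $\chi$ of conductor $p^r>1$, put
\begin{equation}\label{eq:euler}
 \cE_p(\pi,\chi,j)=\frac{\big(\varepsilon_V(p)\,p^{(m+2)j}\mu_1(p)\cdots\mu_m(p)\big)^r}{G(\chi)^{m+2}},
\end{equation}
and let $\varkappa_{j,\chi}$ be the character $x\mapsto x^j\chi(x)^{-1}$ of $\Z_p^\times$. As in \cite{LW20}, a \emph{pseudo-measure} is an element of the total fraction ring of $\cO[[\Z_p^\times]]$, where $\cO$ is the ring of integers of a finite extension of $\Q_p$.

\begin{mainthm}\label{thm:C}
Let $\sigma$ be an auxiliary form for $\pi$. Let $p$ be a prime, outside a finite set depending on $\pi$ and $\sigma$, at which both are ordinary. There are a pseudo-measure $L_p(\pi)$ and constants $c_1,\dots,c_{a_m}\in\overline{\Q}{}_p^\times$ such that
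\[
 L_p(\pi)(\varkappa_{j,\chi})=c_j\,\cE_p(\pi,\chi,j)\,\frac{L(\pi,\chi,j)}{(2\pi i)^{(m+2)j}\,\Omega_\pi}
\]
for all but finitely many critical pairs $(j,\chi)$ with $\chi$ of $p$-power conductor.
\end{mainthm}

Theorem \ref{thm:C} falls short of the full conjecture of Coates and Perrin-Riou in three ways. We need one auxiliary form to be ordinary at $p$; one expects this to be possible for a set of primes of density one, but we cannot prove it. We do not locate the finitely many poles of $L_p(\pi)$. Finally, we do not compute the $c_j$. The last point does not arise for constant coefficients, where $a_m=1$.

All three theorems use the endoscopic transfer for odd orthogonal groups (Theorem \ref{thm:transfer}). Like every application of \cite{Art13}, they therefore rely on the twisted weighted fundamental lemma.

\subsection{Outline of the construction}

A vector $e$ determines a subgroup $H=\SO(2m,1)$, and hence a totally geodesic hypersurface $Y_H$. We restrict the $m$-form attached to $\pi$ to $Y_H$ and pair it with an Eisenstein $m$-form induced from $\chi$ and $\sigma$. This is a cohomological form of an integral of Sugano \cite{Sug85,GPSR97}, and its value is essentially
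\begin{equation}\label{eq:outline}
 B(v,\varphi)\cdot\frac{L(\pi,\chi,j)}{L(\sigma,\chi,j+\frac12)\,L(\chi^2,2j)}.
\end{equation}
The Eisenstein class is rational and the denominator is already understood, so one can solve for the numerator. This use of Eisenstein classes goes back to Harder \cite{Har75} and Mahnkopf \cite{Mah05}.

In \S\ref{sec:fourier} we show that \eqref{eq:outline} can be made non-zero. The archimedean integrals for different $j$ satisfy a recurrence, which comes from the equation $d\omega=0$. The first integral is non-zero because odd-dimensional hyperbolic space has no $L^2$ harmonic forms. (For constant coefficients, Kobayashi and Speh \cite{KS18} proved a related non-vanishing theorem by explicit calculation.) We then use the freedom in $e$ to impose a condition on $\sigma$ at one prime, which makes its parameter generic.

For Theorem \ref{thm:C} we do not construct integral Eisenstein classes. The cusp form $\pi$ and the boundary of $Y_H$ both give elements of the ordinary $\Lambda$-adic homology of $Y_H$; the first is obtained from an open orbit, in the spirit of \cite{LW20,LRZ}. We show that in the Eisenstein quotient the element coming from $\pi$ is a combination of boundary elements, with coefficients in the fraction ring of $\Lambda$. Since the boundary values of the Eisenstein classes are known, this interpolates \eqref{eq:outline}. The factor at $p$ is computed in the appendix.

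\section{Preliminaries and notation}

\subsection{Basic notation}

The space $V$ is isotropic, so $V=\Q f_+\oplus V_0\oplus\Q f_-$, with $f_\pm$ a hyperbolic pair and $V_0$ positive definite. Let $G=\SO(V)$. The stabiliser of $\Q f_+$ is $P_G=(\GL_1\times\SO(V_0))N_G$. We write $u\mapsto n(u)$ for the isomorphism $V_0\cong N_G$, so that $a\,n(u)a^{-1}=n(au)$ for $a\in\GL_1$. Given $0\ne e\in V_0$, put
\[
 W=e^\perp,\quad W_0=W\cap V_0,\quad H=\SO(W),\quad M=\SO(W_0),\quad P=P_G\cap H=(\GL_1\times M)N .
\]
The Lie algebras of $N\subset N_G$ are $\n=W_0\subset\n_G=V_0$. Set $e'=e/\langle e,e\rangle$.

Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=\exp(2\pi ix)$. We identify a Dirichlet character $\chi$ with the id\`ele class character satisfying $\chi_\ell(\ell)=\chi(\ell)$ at unramified primes. Parabolic induction is normalised. Haar measures at finite places give rational volume to compact open subgroups.

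Fix integers $\lambda_1\ge\dots\ge\lambda_m\ge0$, and put $a_i=\lambda_i+m+1-i$. Let $F$ be the representation of $G$ of highest weight $(\lambda_1,\dots,\lambda_m,0)$. It is defined over $\Q$, and we fix an invariant pairing on it. The \emph{weight} of a cochain or cohomology class with values in $F$ means the weight of $\GL_1$ on the factor $F$. The restriction of $F$ to $H$ is the multiplicity-free sum of the representations $F_\nu$ with $\lambda_1\ge\nu_1\ge\dots\ge\lambda_m\ge\nu_m\ge0$. We need two cases of Kostant's theorem \cite{Kos61}:
\begin{enumerate}[(K1)]
\item $\h^{m-1}(\n_G,F)$ is concentrated in weight $\lambda_m$.
\item $\h^{m-1}(\n,F_\nu)$ has weight $\nu_m$, and its dual $\h^m(\n,F_\nu)$ has weight $-\nu_m$. Both are irreducible under $M$, of highest weight $(\nu_1+1,\dots,\nu_{m-1}+1)$.
\end{enumerate}

\subsection{Locally symmetric spaces}

A superscript $+$ denotes intersection with the identity component of the real points. For neat levels $K$, let
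\[
 Y_G(K)=G(\Q)^+\backslash\big(\mathcal H^{2m+1}\times G(\A_f)/K\big),\qquad
 Y_H(K)=H(\Q)^+\backslash\big(\mathcal H^{2m}\times H(\A_f)/K\big),
\]
where $\mathcal H^d$ is hyperbolic $d$-space. We omit $K$ when taking the direct limit of cohomology over all levels. The maps $Y_H\to Y_G$ are proper.

The Borel--Serre boundaries are finite unions of tori. Thus $\h^m(\partial Y_H,F_\nu)$ is the space of smooth functions $N(\A_f)\backslash H(\A_f)\to\h^m(\n,F_\nu)$ which are left equivariant under $P(\Q)^+$, and similarly for $G$. A class whose restriction to the boundary is zero is represented by a square-integrable harmonic form \cite{Har75}.

\subsection{Cusp forms and their modular symbols}

Throughout, $\pi$ is a cuspidal automorphic representation of $G(\A)$ with $\h^m(\mathfrak g,\SO(2m+1);\pi_\infty\otimes F)\neq0$. This space is then a line, and $\pi_\infty$ is the tempered representation induced from $\sgn^\delta$ on $\GL_1$ and the representation of $\SO(2m)$ of highest weight $(\lambda_1+1,\dots,\lambda_m+1)$ \cite[VI.4]{BW00}. So the archimedean $L$-factor is $\Gamma_\R(s+\delta)^2\prod_i\Gamma_\C(s+a_i)$, which gives the critical pairs listed above. Each $v\in\pi_f$ defines an $F$-valued $m$-form $\omega_v$ on $Y_G$ which is closed, coclosed and rapidly decreasing. It has a class in $\h^m_{\mathrm c}(Y_G,F_\C)$ \cite{Bor81}.

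We assume that $\pi$ is of general type. Fix a finite set $S_\pi$ outside which $V$ and $\pi$ are unramified and the Satake parameters of $\pi$ are those of the isobaric sum. The function $L(\pi,\chi,s)$ is the Euler product over the primes outside $S_\pi$ at which $\chi$ is unramified. By Jacquet and Shalika \cite{JS}, it has no zeros on $\Re s\ge1$, and each Satake eigenvalue $z$ at $\ell\notin S_\pi$ satisfies
\begin{equation}\label{eq:JS}
 \ell^{-1/2}<|z|<\ell^{1/2}.
\end{equation}

\begin{lemma}\label{lem:rational}
After replacing $\pi$ by an isomorphic cuspidal representation, there are a number field $E$ and an $E$-structure on $\pi_f$ for which $v\mapsto[\omega_v]\in\h^m_{\mathrm c}(Y_G,F_\C)$ is defined over $E$.
\end{lemma}

\begin{proof}
Fix $K$ with $\pi_f^K\ne0$, and consider the generalised eigenspace of $\h^m_{\mathrm c}(Y_G(K),F_\C)$ with the unramified Hecke eigenvalues of $\pi$. By (K1), every eigensystem in $\h^{m-1}(\partial Y_G,F)$ has a Satake eigenvalue of absolute value $\ell^{a_m}$. So by \eqref{eq:JS} our eigenspace injects into $\h^m$, and is represented by square-integrable harmonic $m$-forms. These are tempered at infinity, hence cuspidal \cite{Wal84}. The eigenspace is therefore a semisimple Hecke module made of cuspidal classes, and it is defined over $\overline\Q$. Choose a submodule isomorphic to $\pi_f^K$ which is defined over a number field.
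\end{proof}

We shall enlarge $E$ finitely many times.

\subsection{The Coates--Perrin-Riou conjecture}\label{sec:CPR}

Fix an isomorphism $\C\cong\overline\Q_p$. For $p\notin S_\pi$, a Borel subgroup of $G(\Q_p)$ has torus $(\Q_p^\times)^m\times\SO(2)$, and $\SO(2)$ is split if and only if $\varepsilon_V(p)=1$. Write $I_G(\mu)$ for the principal series induced from $\mu=(\mu_1,\dots,\mu_m,\theta)$, and define $I_H$ and $I_M$ similarly. We say that $\pi$ is \emph{ordinary} at $p$ if $\pi_p$ is a quotient of an unramified $I_G(\mu)$ with $\ord_p\mu_i(p)=a_i$ for all $i$.

For $j\ge1$ and $\chi$ ramified, the recipe of \cite{CPR89} attaches a factor $(p^j/z)^r/G(\chi)$ to each of the $m+2$ Satake eigenvalues $z$ of valuation $\le0$. The two middle eigenvalues have product $\varepsilon_V(p)$. The predicted factor is therefore \eqref{eq:euler}.

\subsection{Odd orthogonal groups}

\begin{theorem}[Arthur \cite{Art13}; for inner forms see \cite{Shi24,Ish}]\label{thm:transfer}
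A discrete automorphic representation of an odd special orthogonal group over $\Q$ has a parameter $\boxplus_i\,\Sigma_i\boxtimes[d_i]$, where $\Sigma_i$ is a self-dual cuspidal representation of a general linear group, of symplectic type if $d_i$ is odd. The parameter gives the infinitesimal character, and it gives the Satake parameter at each odd prime where the group and the representation are unramified.
\end{theorem}

The parameter is \emph{generic} if every $d_i=1$. Let $\sigma$ be an automorphic representation of $M$ with a generic parameter and infinitesimal character $b_1>\dots>b_{m-1}>a_m$. Its unramified components are tempered \cite{Clo13}. We call $\sigma$ ordinary at $p$ if $\sigma_p$ is a quotient of an unramified $I_M(\sigma_1,\dots,\sigma_{m-1})$ with $\ord_p\sigma_i(p)=b_i$. For $1\le j\le a_m$, the point $j+\frac12$ is critical for each $\Sigma_i$ and lies in the region of absolute convergence.

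\begin{theorem}\label{thm:sympl}
Let $(j,\chi)$ run over the critical pairs.
\begin{enumerate}[(i)]
\item {\rm(Jiang--Sun--Tian \cite[Theorem 1.1]{JST}.)} There is $\Omega_\sigma\in\C^\times$ such that, if $E$ is large enough,
\[L(\sigma,\chi,j+\tfrac12)\in(2\pi i)^{(m-1)j}G(\chi)^{m-1}\Omega_\sigma\cdot E(\chi)^\times.\]
\item {\rm(\cite{AG94,DJR20}, in the normalisation of \cite{BDW}.)} If $\sigma$ is ordinary at $p$, there is a bounded measure on $\Z_p^\times$ whose value at $\varkappa_{j,\chi}$, for $\chi$ of conductor $p^r>1$, is a non-zero constant depending only on $j$ times
\[
 \big(p^{(m-1)(j+1/2)}\sigma_1(p)\cdots\sigma_{m-1}(p)\big)^r\,G(\chi)^{1-m}\,L(\sigma,\chi,j+\tfrac12).
\]
\end{enumerate}
\end{theorem}

The cited results concern a single $\Sigma_i$, and we have multiplied them together. Each $\Sigma_i$ is ordinary if $\sigma$ is: its Newton polygon lies on or above its Hodge polygon, and equality holds for the sum. Both statements are unaffected by removing finitely many Euler factors.

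\section{Fourier coefficients and auxiliary forms}\label{sec:fourier}

\subsection{The Fourier coefficients}

Write $\mathcal H^{2m+1}=N_G(\R)\times\R_{>0}$, with coordinates $(u,t)$, and trivialise all bundles by left translation under $N_G(\R)$. Let $\partial$ be the differential of the Lie algebra complex $C^\bullet=\bigwedge^\bullet V_0^*\otimes F_\C$. It raises the weight by one. Put $\xi=\langle\,\cdot\,,e\rangle\in V_0^*$.

The Fourier coefficient of $\omega_v$ for the character $\psi\circ\xi$ of $N_G(\A)$, evaluated at $1\in G(\A_f)$, has the form
\[
 \omega_{v,e}=\exp(2\pi i\,\xi(u))\Big(\alpha(t)+\frac{dt}t\wedge\beta(t)\Big),\qquad \alpha(t)\in C^m,\quad\beta(t)\in C^{m-1}.
\]
It decreases rapidly as $t\to\infty$. Since it is closed,
\begin{equation}\label{eq:closed}
 t\alpha'=\partial\beta+2\pi i\,\xi\wedge\beta,\qquad \partial\alpha+2\pi i\,\xi\wedge\alpha=0 .
\end{equation}
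Let $\alpha_w,\beta_w$ be the components of weight $w$. At height $t$, a fixed cochain of degree $k$ and weight $w$ has norm proportional to $t^{k-w}$. As $\pi_\infty$ is tempered, the norm of $\omega_{v,e}$ is $O(t^m|\log t|^c)$ as $t\to0$, for some $c$ \cite[\S15.2]{Wal92}. Hence
\begin{equation}\label{eq:bound}
 \alpha_w=O(t^w|\log t|^c),\qquad\beta_w=O(t^{w+1}|\log t|^c).
\end{equation}
For $w\ge0$ we may therefore define
\[
 \Theta_w(v)=\int_0^\infty\beta_w(t)\big|_{\n}\,\frac{dt}t\ \in\ \textstyle\bigwedge^{m-1}\n^*\otimes F_\C .
\]
Let $D_w$ be the weight $w$ part of $\h^{m-1}(\n,F)$. The element $e'\in\n_G$ acts on $F$ and induces $M$-equivariant maps $X\colon D_{w-1}\to D_w$.

\begin{proposition}\label{prop:recurrence}
For $0\le w\le\lambda_m$ the map $X^w\colon D_0\to D_w$ is an isomorphism, $\Theta_w(v)$ is a cocycle, and
\[
 [\Theta_w(v)]=(-2\pi i)^{-w}X^w[\Theta_0(v)].
\]
\end{proposition}

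\begin{proof}
By (K2) and the branching law, $D_0,\dots,D_{\lambda_m}$ have the same dimension. By the Hochschild--Serre sequence, the kernel of $X$ is the image of $\h^{m-1}(\n_G,F)$. This has weight $\lambda_m$ by (K1), which proves the first claim.

Restrict the first equation of \eqref{eq:closed} to $\n$ and integrate its part of weight $w+1$. There is no boundary term, by \eqref{eq:bound}, so $\partial\Theta_w=0$. If instead we contract with $e'$ before restricting, Cartan's formula gives
\[
 t(\iota_{e'}\alpha)'=(X+2\pi i)\beta|_\n-\partial\,\iota_{e'}\beta .
\]
Integrating the part of weight $w\ge1$ shows that $X\Theta_{w-1}+2\pi i\,\Theta_w$ is a coboundary.
\end{proof}

\begin{proposition}\label{prop:nonvanishing}
If $\omega_{v,e}\ne0$, then $[\Theta_0(v)]\neq0$.
\end{proposition}

\begin{proof}
Put $A=\sum_wt^{-w}\alpha_w$ and $A'=\sum_wt^{-w-1}\beta_w$. These are the components of $t^{-m}\omega_{v,e}$ in an orthonormal frame. Let $\mathsf w$ be the weight operator and $\partial^*$ the adjoint of $\partial$. The volume form is $t^{-2m}du\,dt/t$, so in view of \eqref{eq:bound} the equations $d\omega_{v,e}=d^*\omega_{v,e}=0$ give
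\[
 t\frac{d}{dt}\begin{pmatrix}A\\A'\end{pmatrix}=Q\begin{pmatrix}A\\A'\end{pmatrix}+O(t^{1/2}),\qquad
 Q=\begin{pmatrix}-\mathsf w&\partial\\ \partial^*&\mathsf w+1\end{pmatrix},
\]
together with $\partial A=O(t^{1/2})$ and $\partial^*A'=O(t^{1/2})$.

The matrix $Q$ is self-adjoint, and $(A,A')$ grows at most like a power of $\log t$. Solving the system in each eigenspace of $Q$, we find that $(A,A')=(A_0,A_0')+O(t^\epsilon)$ for some $\epsilon>0$, with $(A_0,A_0')\in\ker Q$. Now
\[Q^2=\operatorname{diag}\big(\mathsf w^2+\partial\partial^*,\ (\mathsf w+1)^2+\partial^*\partial\big).\]
Combining this with the two remaining equations, we see that $A_0$ and $A_0'$ are killed by both $\partial$ and $\partial^*$, and have weights $0$ and $-1$. So $A'_0=0$, by (K1).

Let $\mathsf h$ be the orthogonal projection of $C^m$ onto $\ker\partial\cap\ker\partial^*$. Apply it to the weight $0$ part of the first equation of \eqref{eq:closed} and integrate:
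\[
 -A_0=2\pi i\;\mathsf h\big(\xi\wedge\Theta_0(v)\big).
\]
Suppose that $\Theta_0(v)$ is a coboundary for $\n$. Then $\xi\wedge\Theta_0(v)$ is a coboundary for $\n_G$, so $A_0=0$. Hence $\int_0^\infty|\omega_{v,e}|^2t^{-2m}\,dt/t<\infty$.

For $\xi'$ near $\xi$ choose $g_{\xi'}\in\R_{>0}\times\SO(2m)$, depending smoothly on $\xi'$, such that $g_{\xi'}^*\omega_{v,e}$ has frequency $\xi'$. Integrate these forms against a bump function in $\xi'$. By Plancherel's theorem the result is a non-zero square-integrable harmonic $F$-valued form on $\mathcal H^{2m+1}$. No such form exists, because $\SO(2m+1,1)$ has no discrete series \cite{Bor85}.
\end{proof}

\subsection{Auxiliary forms}

The function $h\mapsto[\Theta_0(hv)]$ on $M(\A_f)$ is left equivariant under $M(\Q)$. It is thus an algebraic modular form with values in $D_0$. For an algebraic modular form $\varphi$ with values in $D_0^\vee$, set
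\[
 B(v,\varphi)=\int_{M(\Q)\backslash M(\A_f)}\big\langle[\Theta_0(hv)],\varphi(h)\big\rangle\,dh .
\]
This is a Bessel functional: it is invariant under $M(\A_f)$, and $N_G(\A_f)$ acts on it through $\psi\circ\xi$.

\begin{definition}\label{def:aux}
An \emph{auxiliary form} for $\pi$ consists of a vector $e$ and an irreducible subrepresentation $\sigma_f$, defined over $\overline\Q$, of the algebraic modular forms with values in an irreducible summand of $D_0^\vee$. We require that the corresponding automorphic representation $\sigma$ has a generic parameter, and that $B\ne0$ on $\pi_f\otimes\sigma_f$.
\end{definition}

By (K2) the summand is indexed by integers $\nu_1,\dots,\nu_{m-1}$. The infinitesimal character of $\sigma$ is $b_i=\nu_i+m-i+\frac12$, so $b_{m-1}>a_m$.

\begin{theorem}\label{thm:existence}
Auxiliary forms exist.
\end{theorem}

\begin{proof}
Choose an odd prime $q\notin S_\pi$ at which $V$ is split. For an anisotropic $e_0\in V_0\otimes\Q_q$, the corresponding group $M$ is split. Let $T$ be the element of its spherical Hecke algebra with Satake transform $\prod_{i\ne k}(z_i-qz_k)$, where $z_1,\dots,z_{2m-2}$ are the Satake eigenvalues. By Theorem \ref{thm:transfer}, an automorphic representation on which $T$ is non-zero has a generic parameter.

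We first show that, for a suitable $e_0$, the operator $T$ is non-zero on the twisted Jacquet module $J_{e_0}(\pi_q)$ of $\pi_q$ along $N_G$. Let $I=\Ind_{P_G}^G(\mu_1\otimes I_0)$ be a principal series with $\pi_q$ as a subquotient. The functions supported on the open cell give a submodule $I_0|_M\subset J_{e_0}(I)$. By Lemma \ref{lem:open}(b), applied to $V_0$, an unramified principal series of $M$ in general position is a quotient of $I_0|_M$. By exactness it is a subquotient of $J_{e_0}(\pi')$ for some irreducible subquotient $\pi'$ of $I$.

The representation $I$ extends to a principal series of the connected similitude group. That group has connected centre, and no root takes the value $q^{\pm1}$ on the Satake parameter, by \eqref{eq:JS}. So the extension is irreducible \cite{Kat82}. Hence $\pi'$ is conjugate to $\pi_q$ by a similitude, which we may take in the maximal torus. Conjugating $e_0$ by it proves the claim.

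Choose $v_1\in\pi_q$ such that $Tv_1$ is non-zero in $J_{e_0}(\pi_q)$. Let $\mathcal U$ be a compact open subgroup of the Levi of $P_G(\Q_q)$ fixing $Tv_1$. The orbit $\mathcal Ue_0$ is open and compact. Let $v_q$ be the convolution of $Tv_1$ with the function on $N_G(\Q_q)$ whose Fourier transform is the indicator function of $\mathcal Ue_0$. Then $v_q\ne0$, because it has the same image as $Tv_1$ in $J_{e_0}(\pi_q)$.

By weak approximation at $q$, there is a vector $v^q$ away from $q$ such that $\omega_{v_q\otimes v^q}$ is non-zero on $\mathcal H^{2m+1}\times\{1\}$. It has a non-zero Fourier coefficient, whose index $e\in V_0$ must lie in $\mathcal Ue_0$, say $e=ue_0$. This coefficient equals that of $v=Tv_1\otimes v^q$, so $[\Theta_0(v)]\ne0$ by Proposition \ref{prop:nonvanishing}. Moreover $Tv_1=(uTu^{-1})(uv_1)$, and $uTu^{-1}$ is the operator $T$ for the vector $e$. Hence $B$ is non-zero on some irreducible $\sigma_f$ on which this operator is non-zero. The space of algebraic modular forms is semisimple and defined over $\overline\Q$, so $\sigma_f$ can be taken over $\overline\Q$.
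\end{proof}

From now on we fix an auxiliary form, defined over $E$. By the uniqueness of Bessel models \cite[\S15]{GGP12}, we have $B=\bigotimes_\ell B_\ell$. Fix a finite set $S\supset S_\pi\cup\{2\}$ outside which $V_0$, $W_0$ and $\sigma$ are unramified, $\langle e,e\rangle$ is a unit, and $B_\ell$ takes the value $1$ on the spherical vectors.

\section{Eisenstein classes and algebraicity}

\subsection{Eisenstein series}

Let $1\le j\le a_m$. Put $s_j=j-\frac12$ and $\nu=(\nu_1,\dots,\nu_{m-1},j-1)$. By Poincar\'e duality, $D_{j-1}^\vee$ is the weight $1-j$ part of $\h^m(\n,F)$. Using $X^{j-1}$, we regard elements of $\sigma_f$ as functions with values in $\h^m(\n,F_\nu)$, and we lift these values $M$-equivariantly to cocycles of weight $1-j$. Let
\[
 I(\chi,s)=\Ind_{P(\A_f)}^{H(\A_f)}\big(\chi|\cdot|^s\otimes\sigma_f\big).
\]
An element $f\in I(\chi,s_j)$ satisfies $f(ah)=\chi(a)|a|^{j+m-1}f(h)$ for $a\in\A_f^\times$. Hence $\Phi_f(h)=f(h)(1)$ is a class in $\h^m(\partial Y_H,F_{\nu,\C})$. Extend $f$ to a flat section $f_s$, view cocycles as $N(\R)$-invariant forms, and put
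\[
 \Eis(f,s)=\sum_{\gamma\in P(\Q)^+\backslash H(\Q)^+}\gamma^*\big(t^{s-s_j}\Phi_{f_s}\big).
\]

\begin{proposition}\label{prop:eis}
Suppose that $(j,\chi)$ is not exceptional.
\begin{enumerate}[(i)]
\item A class in $\h^m(Y_H,F_{\nu,\C})$ with the unramified Hecke eigenvalues of $I(\chi,s_j)$ is determined by its restriction to the boundary.
\item $\Eis(f,s)$ is holomorphic at $s_j$. Its value there is closed, and its class $\Eis(f)$ restricts to $\Phi_f$.
\item The map $f\mapsto\Eis(f)$ commutes with $H(\A_f)$ and with $\Aut(\C/E(\chi))$.
\end{enumerate}
\end{proposition}

\begin{proof}
No discrete automorphic representation of $H$ has these eigenvalues. Indeed, by Theorem \ref{thm:transfer} and the uniqueness of isobaric decompositions \cite{JS}, the only non-unitary cuspidal constituents of its parameter would be $\chi|\cdot|^{s_j}$ and $\chi^{-1}|\cdot|^{-s_j}$. They would have to form a block $\chi\boxtimes[2]$, which forces $j=1$ and $\chi^2=1$.

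This proves (i). It also proves holomorphy, since the leading term at a pole would be square-integrable. The rest of (ii) is the usual argument of \cite{Har75}. The form $d\Eis(f,s)$ is $s-s_j$ times an Eisenstein series which is holomorphic at $s_j$ for the same reason. The constant term at $s_j$ is $\Phi_f$ plus a closed form whose class on the horosphere of height $t$ is proportional to $t^{-2s_j}$; that class is independent of $t$, so it is zero. Part (iii) follows from (i) and (ii).
\end{proof}

\subsection{An integral formula}

For $v\in\pi_f$ and $x\in\h^m(Y_H,F_\C)$, put
\[
 [v,x]=\vol(K)\int_{Y_H(K)}\omega_v\wedge x
\]
for any sufficiently small $K$. This pairing is $H(\A_f)$-invariant, and is defined over $E$ by Lemma \ref{lem:rational}. It can be computed with any representative of $x$ of moderate growth \cite{Bor81}. Let $\cZ_\ell(v_\ell,f_\ell)$ be the value at $s=s_j$ of
\begin{equation}\label{eq:local}
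 \int_{P(\Q_\ell)\backslash H(\Q_\ell)}\int_{\Q_\ell^\times}B_\ell\big(ahv_\ell,f_{\ell,s}(h)\big)\,\chi_\ell(a)|a|^{s-m+1/2}\,d^\times a\,dh .
\end{equation}
For all the ramified data that we use, \eqref{eq:local} will be a polynomial in $\ell^{\pm s}$.

\begin{theorem}\label{thm:integral}
Let $(j,\chi)$ be critical and not exceptional. Let $S'\supset S$ contain the primes at which $\chi$ ramifies, and let $v$ and $f$ be pure tensors which are spherical outside $S'$. Suppose that \eqref{eq:local} is entire and non-zero at $s_j$ for $\ell\in S'$. Then $L(\pi,\chi,s)$ is holomorphic at $s=j$, and
\[
 [v,\Eis(f)]=C\,(-2\pi i)^{1-j}\frac{L^{S'}(\pi,\chi,j)}{L^{S'}(\sigma,\chi,j+\frac12)\,L^{S'}(\chi^2,2j)}\prod_{\ell\in S'}\cZ_\ell(v_\ell,f_\ell),
\]
where $C\in\Q^\times$ depends only on the choice of measures.
\end{theorem}

\begin{proof}
Unfold the Eisenstein series for $\Re s\gg0$. Integration over $N(\Q)\backslash N(\A)$ replaces $\omega_v$ by the sum of its Fourier coefficients of index $ce$, for $c\in\Q^\times$. The form $\Phi_{f_s}$ has weight $1-j$ and does not involve $dt$, so only the components $\beta_{j-1}|_\n$ contribute. The terms with $c>0$ unfold the quotient by $\Q_{>0}\subset P(\Q)^+$. They give the product over all $\ell$ of the integrals \eqref{eq:local}, except that in the definition of $B$ the class $[\Theta_0]$ is replaced by
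\[
 \int_0^\infty\beta_{j-1}(t)\big|_\n\;t^{s-s_j}\,\frac{dt}t .
\]
This defines another Bessel functional, so it equals $c(s)B$ for a scalar $c(s)$. By \eqref{eq:bound}, $c(s)$ is holomorphic for $\Re s>s_j-1$. By Proposition \ref{prop:recurrence}, $c(s_j)=(-2\pi i)^{1-j}$.

The terms with $c<0$ are the translates of those with $c>0$ by $-1\in\SO(V_0)(\Q)$. This element is the product of $-1\in\GL_1$ and the central element $-1\in G$. It acts on cochains of degree $m-1$ and weight $j-1$ by $(-1)^{m+j+\sum\lambda_i}$. The central element acts on $\pi_f$ as it does on $\pi_\infty$, namely by $(-1)^{\delta+m+\sum\lambda_i}$. The element $-1\in\GL_1(\A_f)$ contributes $\chi(-1)$. The total sign is $(-1)^{j+\delta}\chi(-1)=1$, so these terms double the integral.

Finally, at an unramified prime the integral \eqref{eq:local} equals
\[
 \frac{L_\ell(\pi,\chi,s+\frac12)}{L_\ell(\sigma,\chi,s+1)\,L_\ell(\chi^2,2s+1)}
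\]
by \cite{Sug85,GPSR97}. The theorem follows by analytic continuation.
\end{proof}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:test}

Choose $E$-rational pure tensors $v,\varphi$ with $B(v,\varphi)\ne0$, and enlarge $S$ so that they are spherical outside $S$. For $\ell\in S$ choose an open subgroup $\mathcal U_\ell\subset\Z_\ell^\times\subset\GL_1(\Q_\ell)$ fixing $v_\ell$; for $\ell\notin S$ put $\mathcal U_\ell=\Z_\ell^\times$. Enlarge $E$ so that the cyclotomic character of $\Aut(\C/E)$ takes values in $\prod\mathcal U_\ell$.

Let $S'$ be the union of $S$ and the primes at which $\chi$ ramifies. For $\ell\in S'$ put
\begin{equation}\label{eq:test}
 v_{\ell,\chi}=\int_{\Q_\ell}\Big(\int_{\mathcal U_\ell}\chi_\ell(a)^{-1}\psi_\ell(-ax)\,da\Big)\,n(xe')v_\ell\,dx .
\end{equation}
By Fourier inversion, $B_\ell(av_{\ell,\chi},\varphi_\ell)$ equals $\chi_\ell(a)^{-1}B_\ell(v_\ell,\varphi_\ell)$ for $a\in\mathcal U_\ell$ and vanishes otherwise. Let $f_\ell$ be supported on $P(\Q_\ell)K'_\ell$ and equal to $\varphi_\ell$ on $K'_\ell$, for a sufficiently small compact open subgroup $K'_\ell$. Then \eqref{eq:local} is independent of $s$, and is a non-zero rational multiple of $B_\ell(v_\ell,\varphi_\ell)$.

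Let $v_\chi$ and $f$ be the resulting global vectors. The section $f$ is fixed by $\Aut(\C/E(\chi))$. An element of this group with cyclotomic character $k$ multiplies $v_\chi$ by $\prod_\ell\chi_\ell(k_\ell)$, as one sees from \eqref{eq:test}. It multiplies $G(\chi)$ by the same number. So $[v_\chi,\Eis(f)]\in G(\chi)E(\chi)$, by Proposition \ref{prop:eis}(iii).

We have $L(\chi^2,2j)\in(2\pi i)^{2j}G(\chi)^2E(\chi)^\times$. The Euler factors of $\pi$ at $s=j$ and $\ell\notin S_\pi$ lie in $E(\chi)^\times$, by \eqref{eq:JS}. Theorems \ref{thm:integral} and \ref{thm:sympl}(i) now give Theorem \ref{thm:A}, with
\[
 \Omega_\pi=\frac{\Omega_\sigma}{2\pi i\,B(v,\varphi)} .
\]

Non-exceptional critical pairs exist, and the corresponding $L$-values are non-zero. So the class of $\Omega_\pi$ modulo $\overline\Q{}^\times$ depends on none of $e$, $\sigma$, $v$, $\varphi$. Together with Theorem \ref{thm:existence}, this proves Theorem \ref{thm:B}.\qed

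\section{The $p$-adic $L$-function}

Let $p\notin S$ be a prime at which $\pi$ and $\sigma$ are ordinary. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and let $\Lambda=\cO[[\Z_p^\times]]$. From now on $\chi$ has conductor $p^r$ with $r\ge2$. We write $A\doteq A'$ if $A=c_j\chi(u)A'$, where $c_j\ne0$ is independent of $\chi$ and $u\in\Z_p^\times$ is independent of $j$ and $\chi$. Since $\chi(u)=u^j\varkappa_{j,\chi}(u)^{-1}$, such factors do not affect the existence of an interpolating function.

At the primes of $S$ we use the data of \S\ref{sec:test}. The vector $v^p$ and the groups $K'_\ell$ are now independent of $\chi$. Fix a neat tame level $K^p\subset H(\A_f^p)$, hyperspecial outside $S$, which fixes $v^p$ and all the sections $f^p$. We omit it from the notation.

\subsection{Ordinary cohomology}

Choose a basis $e_1=f_+,e_2,\dots,e_m,e_0,e_{-m},\dots,e_{-1}=f_-$ of a self-dual lattice in $W\otimes\Q_p$, with the $e_{\pm i}$ mutually orthogonal hyperbolic pairs and $e_0$ orthogonal to them. Let $T\cN\subset H$ and $T_G\cN_G\subset G$ be the Borel subgroups fixing the flag of $(e_1,\dots,e_m)$. Let $\overline\cN$ be opposite to $\cN$, and put $\tau=(p^m,\dots,p)\in T(\Q_p)$. For $r\ge1$ define
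\begin{gather*}
 T_r=\{t\in T(\Z_p):t\equiv1\bmod p,\ t_m\equiv1\bmod p^r\},\qquad\cN_r=\tau^r\cN(\Z_p)\tau^{-r},\\
 K_r=\overline\cN(p^r\Z_p)\,T_r\,\cN(\Z_p),\qquad J_r=\overline\cN(p\Z_p)\,T_r\,\cN_r .
\end{gather*}
The group $J_r$ is the intersection of $\tau^rK_r\tau^{-r}$ with the principal congruence subgroup of level $p$. Let $U_p=\sum_{n\in\cN(\Z_p)/\cN_1}n\tau$.

Choose lattices $F_\cO$ and $F_{\nu,\cO}$ which are stable under $G(\Z_p)$ and $H(\Z_p)$ respectively, and are sums of their weight spaces. Let $\pr$ denote projection to the lowest weight line. The operator $\nu(\tau)\tau$ preserves $F_{\nu,\cO}$, and its $r$-th power is congruent to $\pr$ modulo $p^r$. Let $\eo$ be the ordinary projector of $\nu(\tau)U_p$, composed with the projector to the invariants of the roots of unity in the first $m-1$ coordinates of $T$. Define
\[
 \fM=\Big(\varinjlim_r\ \eo\h^m\big(Y_H(K_r),F_{\nu,\cO}\otimes\Q_p/\Z_p\big)\Big)^\vee ,
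\]
and let $a\in\Z_p^\times$ act as $a^j$ times $(1,\dots,1,a)\in T(\Z_p)$. An element $\Xi\in\fM$ has a value $\Xi(x)$ on each ordinary class $x\in\h^m(Y_H(K_r),F_\nu\otimes\overline\Q_p)$.

\begin{proposition}[cf.~Hida \cite{Hid95}]\label{prop:hida}\
\begin{enumerate}[(i)]
\item The maps $\pr$ identify the modules $\fM$ for different $j$, compatibly with $\Lambda$ and with the Hecke operators away from $p$.
\item $\fM$ is finitely generated over $\Lambda$.
\item For all but finitely many $\chi$, each $\varkappa_{1,\chi}$-linear map $\fM\to\overline\Q_p$ is evaluation at a unique ordinary class of level $K_r$, with $j=1$. The torus $T(\Z_p)$ acts on this class by $t\mapsto\chi_p(t_m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\pr\colon F_{\nu,\cO}/p^r\to\cO/p^r$ is equivariant for the character $\prod_{i<m}t_i^{-\nu_i}$ of $K_r$, which does not involve $j$. Its kernel is killed by $(\nu(\tau)\tau)^r$, so it induces an isomorphism on ordinary cohomology. The element $(1,\dots,1,a)$ acts on the lowest weight line by $a^{1-j}$, and the factor $a^j$ compensates for this. This proves (i).

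Let $\fM^i$ be the analogue of $\fM$ in degree $i$. Shrinking the factor $\overline\cN(p^r\Z_p)$ of $K_r$ does not change ordinary cohomology, since a power of $U_p$ restores the level. The Hochschild--Serre sequence for the procyclic group $\Gamma_r=1+p^r\Z_p$, acting through the last coordinate of $T$, therefore gives
\[
 0\to(\fM^i)_{\Gamma_r}\to\eo\h_i\big(Y_H(K_r),F_{\nu,\cO}^\vee\big)\to(\fM^{i-1})^{\Gamma_r}\to0 .
\]
By Nakayama's lemma every $\fM^i$ is finitely generated. Consequently only finitely many characters occur in the spaces $(\fM^{m-1})^{\Gamma_r}\otimes\overline\Q_p$, and (iii) follows.
\end{proof}

\subsection{The element attached to $\pi$}\label{sec:Xi}

We regard elements of principal series as functions of isotropic frames. We use the base point $(x^0,y^0)$ and the invariant $\kappa(x,y)$ of \S\ref{sec:frames}. Recall from there that $y^0=(e_{-1},\dots,e_{-m})$, and that $\kappa$ depends only on the two flags and on the scaling of $y_m$, in which it is linear.

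Let $v^0\in I_G(\mu)$ be the function which equals $1$ on $\cN_G(\Z_p)y^0$ and is supported on the corresponding flags. It is fixed by the Iwahori subgroup $\mathrm{Iw}$ of $G(\Z_p)$. It is an eigenvector for the operator $U_p$ of $G$ attached to $\tau$, with eigenvalue $u=(\delta_G^{1/2}\mu)(\tau)^{-1}$, where $\delta_G$ is the modulus character. Ordinarity says that $\lambda(\tau)u$ is a unit. Define a set of flags
\[
 \mathcal X_r=\{x:\ x\equiv x^0\bmod p,\ \ \kappa(x,y^0)\equiv1\bmod p^r\},
\]
and let $v_r\in I_G(\mu)$ be its indicator function on integral frames. The group $J_r$ fixes $y^0$ modulo $p^r$ up to $T_r$, so $v_r$ is $J_r$-invariant. Also
\begin{equation}\label{eq:distribution}
 v_r=\sum_{t\in T_r/T_{r+1}}t\,v_{r+1}.
\end{equation}
We use the same letters for the images of these vectors in $\pi_p$, tensored with $v^p$.

\begin{theorem}\label{thm:Xi}
There are $\Xi_\pi\in\fM$ and non-zero constants $c'_j$ such that, for every $j$ and every ordinary class $x$ of level $K_r$ with coefficients in $F_\nu$,
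\[
 \Xi_\pi(x)=c'_j\,\vol(J_r)^{-1}\,[v_r,\ \tau^rU_p^{-r}x].
\]
\end{theorem}

\begin{proof}
\emph{Independence of $r$.} Put $x_r=\tau^rU_p^{-r}x$. Then $x_r=\sum_{n\in\cN_r/\cN_{r+1}}nx_{r+1}$, and $x_{r+1}$ is $T_r$-invariant. By \eqref{eq:distribution} and the invariance of the pairing,
\[
 [v_r,x_r]=[\cN_r:\cN_{r+1}]\,[T_r:T_{r+1}]\,[v_{r+1},x_{r+1}]=[J_r:J_{r+1}]\,[v_{r+1},x_{r+1}].
\]

\emph{Integrality.} Scale so that $v^0$ is the image of a class $z^0$ in compactly supported cohomology of level $\mathrm{Iw}$ with coefficients in $F_\cO$. Write $x^0=gy^0$ with $g\in G(\Z_p)$. Then $v_r$ is a sum of distinct functions
\[
 gn\,u^{-r}\tau^rv^0,\qquad n\in\cN_G(\Z_p)/\tau^r\cN_G(\Z_p)\tau^{-r}.
\]
The group $g\,\mathrm{Iw}\,g^{-1}$, which contains $J_r$, permutes these functions. The stabiliser of each one lies in $(gn\tau^r)\mathrm{Iw}(gn\tau^r)^{-1}$. Since $u^{-1}\tau$ preserves $F_\cO$, the class $gn\,u^{-r}\tau^rz^0$ is integral at that level. Choose one such class in each $J_r$-orbit, restrict it to $Y_H$, take its trace to level $J_r$, and add the results. We obtain a class $z_r\in\h^m_{\mathrm c}(Y_H(J_r),F_\cO)$ lifting the restriction of $v_r$.

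Let $\mathsf b_j$ be a multiple of the $H$-invariant pairing $F\otimes F_\nu\to\overline\Q_p$. Its value on the extremal vectors attached to frames $x,y$ is an $H$-invariant function with the homogeneity of $(\lambda,\nu)$. Since $H$ has an open orbit, we can normalise $\mathsf b_j$ so that this function is
\begin{equation}\label{eq:branching}
 p^c\prod_{i=1}^m(\Delta'_i/\Delta_{i-1})^{\lambda_i}(\Delta_i/\Delta'_i)^{\nu_i},
\end{equation}
in the notation of \S\ref{sec:frames}. Here $c$ is chosen, independently of $j$, so that every $\mathsf b_j$ is integral. Using $\mathsf b_j$, define $\Xi_r(x)=\int_{Y_H(J_r)}z_r\cup x_r$. This is integral on integral ordinary classes, and it also makes sense for classes with torsion coefficients.

\emph{Independence of $j$.} By the projection formula, $\Xi_r(x)$ is a sum of terms indexed by our orbit representatives $n$. In each term the coefficient systems are paired by $\mathsf b_j\big(gn(u^{-1}\tau)^r\,\cdot\,,(\nu(\tau)\tau)^r\,\cdot\,\big)$. Modulo $p^r$ this is $\pr\otimes\pr$, multiplied by a unit independent of $j$ and by the value of \eqref{eq:branching} at $(gny^0,y^0)$. That value depends on $j$ only through $\kappa^{j-1}$, which is $1$ modulo $p^r$ on $\mathcal X_r$. So $\Xi_r$ modulo $p^r$ is independent of $j$, under the identification of Proposition \ref{prop:hida}(i).

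The groups $\eo\h^m(Y_H(K_s),F_{\nu,\cO}/p^s)$ are finite. Along a subsequence of $r$, the restrictions of $\Xi_r$ to each of them are therefore eventually constant. The limit is an element $\Xi_\pi\in\fM$, and it has the stated values by the first step.
\end{proof}

\subsection{The elements attached to the boundary}

Let $w\in H(\Z_p)$ be the Weyl element with $we_m=e_1$ and $we_i=e_{i+1}$ for $1\le i<m$. The group $N_w=N\cap w\cN(\Z_p)w^{-1}$ is isomorphic to $\Z_p^m$. Let $g=(g^p,hw)$, with $g^p\in H(\A_f^p)$ and $h\in M(\Q_p)$.

For every $r$, the boundary torus of $Y_H(K_r)$ indexed by $g$ has a fundamental group whose $p$-adic completion contains $hN_wh^{-1}$. Restrict a class to this torus, restrict further to $hN_wh^{-1}$, and apply $\pr$. This gives an element of $\h^m(\Z_p^m,\cO)=\cO$. The construction is compatible with change of $r$ and factors through $\pr$. So it defines an element $\Xi_g\in\fM$ which is independent of $j$.

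If $x$ has boundary value $\Phi$, then
\begin{equation}\label{eq:boundary}
 \Xi_g(x)=\langle\Phi(g),h\,\zeta_j\rangle,\qquad
 \zeta_j=\textstyle\bigwedge^m\operatorname{Lie}N_w\otimes(\pr\circ w^{-1})\in\h_m(\n,F_\nu^\vee).
\end{equation}
The cycle $\zeta_j$ is Kostant's extremal cycle for $w$. So it is a non-zero highest weight vector of the irreducible $M$-module $\h_m(\n,F_\nu^\vee)$.

\begin{lemma}\label{lem:span}
Let $x$ be an ordinary class with the Hecke eigenvalues of $I(\chi,s_j)$ outside $S\cup\{p\}$, on which $T(\Z_p)$ acts by $\chi_p(t_m)$. If $\Xi_g(x)=0$ for all $g$, then $x=0$.
\end{lemma}

\begin{proof}
Suppose $x\ne0$. Its boundary value $\Phi$ is non-zero, by Proposition \ref{prop:eis}(i). Decompose $\Phi$ under left translation by $\A_f^\times$, into eigenfunctions for characters $\chi'|\cdot|^{j+m-1}$ with $\chi'$ of finite order. Since $\sigma$ is tempered at almost all primes, the Hecke eigenvalues force $\chi'=\chi$.

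Let $Pw'\cN$ be a minimal Bruhat cell in $H(\Q_p)$ on which $\Phi$ is not identically zero. The functions $U_p^k\Phi$ span a finite-dimensional space on which $U_p$ is invertible. They all vanish on the boundary of the cell. So on the cell they are supported in $Pw'\mathcal C$, for a single compact set $\mathcal C\subset\cN(\Q_p)$. Now $U_p^k$ carries such functions to functions supported in $Pw'\tau^k\mathcal C\tau^{-k}\cN(\Z_p)$. Taking $k$ large, we see that on this cell $\Phi$ is supported in $Pw'\cN(\Z_p)$. Hence $\Phi(g^p,hw')\ne0$ for some $g^p$ and some $h\in M(\Q_p)$.

For $a\in\Z_p^\times\subset\GL_1$ we have $ahw'=hw't$ with $t=w'^{-1}aw'$. Therefore $\chi_p(a)=\chi_p(t_m)$. As $\chi_p^2$ is ramified, this forces $t_m=a$, so we may take $w'=w$. Finally, $\Phi(g^p,hw)$ is locally constant in $h$, while the vectors $h\zeta_j$, for $h$ in any open set, span $\h_m(\n,F_\nu^\vee)$. So \eqref{eq:boundary} is non-zero for some $g$.
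\end{proof}

\subsection{Constructing the pseudo-measure}

Put $\eta=\chi_p|\cdot|^{s_j}$, and let
\[
 \cA\colon I_H(\sigma_1,\dots,\sigma_{m-1},\eta^{-1})\longrightarrow I_H(\eta,\sigma_1,\dots,\sigma_{m-1})
\]
be the standard intertwining operator. It is holomorphic because $\eta$ and $\eta^2$ are ramified. Its target maps onto the $p$-component of $I(\chi,s_j)$. Let $f^0$ be the function in the source which equals $1$ on $\cN(\Z_p)y^0$ and is supported on the corresponding flags. Define
\[
 \Eis_{j,\chi}=\Eis(f^p\otimes\cA f^0).
\]
This class has level $K_r$, and $T(\Z_p)$ acts on it by $\chi_p(t_m)$. Its $U_p$-eigenvalue is computed as for $v^0$. The characters $\sigma_1,\dots,\sigma_{m-1},\eta^{-1}$ take values at $p$ of valuations $b_1,\dots,b_{m-1},j-\frac12$, so the class is ordinary. Thus evaluation at $\Eis_{j,\chi}$ is a $\varkappa_{j,\chi}$-linear map on $\fM$.

\begin{lemma}\label{lem:constant}
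There are $z_g\in\Lambda[1/p]$ and non-zero constants $c''_j$, independent of $g$, such that $\Xi_g(\Eis_{j,\chi})=c''_j\,\varkappa_{j,\chi}(z_g)$ for all $j$ and $\chi$.
\end{lemma}

\begin{proof}
We examine each factor of \eqref{eq:boundary}. The section $f^p$ at $g^p$ is a fixed vector multiplied by $\chi(a)|a|^j=\varkappa_{j,\chi}(|a|)$, where $a$ is the $\GL_1$-component of $g^p$.

The Weyl element defining $\cA$, the long element of $M$, and $w$ have lengths $m$, $(m-1)^2$ and $m-1$. These add up to $m^2$, and the product of the three elements is the long element of $H$. Hence $(\cA f^0)(hw)$ vanishes unless $h$ lies in the big cell of $M$. On that cell, the variables of integration and the unipotent coordinates of $h$ are independent root coordinates on $\cN$. So $h\mapsto(\cA f^0)(hw)$ is the analogue of $f^0$ in $I_M(\sigma_1,\dots,\sigma_{m-1})$, up to the value of $\chi$ at a fixed unit.

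Finally, our identifications of the modules $\h_m(\n,F_\nu^\vee)$ for different $j$ are $M$-equivariant. They therefore match the highest weight vectors $\zeta_j$ up to non-zero scalars.
\end{proof}

\begin{theorem}\label{thm:pseudo}
There is a pseudo-measure $\mathcal L$ such that $\mathcal L(\varkappa_{j,\chi})\doteq\Xi_\pi(\Eis_{j,\chi})$ for all but finitely many $(j,\chi)$.
\end{theorem}

\begin{proof}
A spherical Hecke operator $\mathsf T$ at a prime $\ell\notin S\cup\{p\}$ acts on $I(\chi,s_j)$ by a fixed Laurent polynomial in $\chi(\ell)\ell^{-j}=\varkappa_{j,\chi}(\ell)^{-1}$. So its eigenvalue is $\varkappa_{j,\chi}(\vartheta_{\mathsf T})$ for some $\vartheta_{\mathsf T}\in\Lambda[1/p]$. Let $\fM_{\Eis}$ be the quotient of $\fM[1/p]$ by the images of all the operators $\mathsf T-\vartheta_{\mathsf T}$. Let $\mathfrak Q$ be the further quotient by the submodule generated by the $\Xi_g$.

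By Proposition \ref{prop:hida}(iii) and Lemma \ref{lem:span}, the fibre of $\mathfrak Q$ at $\varkappa_{1,\chi}$ is zero for almost all $\chi$. Since $\mathfrak Q$ is finitely generated, it is killed by a non-zero-divisor $d\in\Lambda$. Hence
\[
 d\,\Xi_\pi=\sum_{k=1}^n d_k\,\Xi_{g_k}\quad\text{in }\fM_{\Eis},\qquad d_k\in\Lambda[1/p].
\]
Evaluation at $\Eis_{j,\chi}$ factors through $\fM_{\Eis}$. By Lemma \ref{lem:constant}, the pseudo-measure $\mathcal L=d^{-1}\sum_kd_kz_{g_k}$ has the required value whenever $\varkappa_{j,\chi}(d)\ne0$. This excludes only finitely many pairs, by the Weierstrass preparation theorem.
\end{proof}

\section{Interpolation of critical $L$-values}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $(j,\chi)$ be critical. The function $f_r=\tau^rU_p^{-r}f^0$ equals $1$ on $\cN_ry^0$ and is supported on the corresponding flags. By Theorem \ref{thm:Xi},
\[
 \Xi_\pi(\Eis_{j,\chi})\doteq\vol(J_r)^{-1}\,[v_r,\ \Eis(f^p\otimes\cA f_r)].
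\]
The set $\mathcal X_r\times\cN_ry^0$ lies in the open orbit. On it all the invariants of \S\ref{sec:frames} are units, and $\kappa\equiv1\bmod p^r$. So the kernel \eqref{eq:kernel} for the characters $(\sigma_1,\dots,\sigma_{m-1},\eta^{-1})$ is identically $1$ there. Therefore
\[
 \cZ_p(v_r,\cA f_r)=\mathcal D(j,\chi)\vol(\mathcal X_r)\vol(\cN_r),
\]
where $\mathcal D(j,\chi)$ is the density computed in Theorem \ref{thm:density}. By \eqref{eq:distribution}, the ratio $\vol(\mathcal X_r)\vol(\cN_r)/\vol(J_r)$ is independent of $r$. Theorems \ref{thm:integral}, \ref{thm:pseudo} and \ref{thm:density} now give, for almost all critical pairs,
\[
 \mathcal L(\varkappa_{j,\chi})\doteq
 \Big(\frac{\varepsilon_V(p)\,p^{j}\prod_{i\le m}\mu_i(p)}{p^{(m-1)/2}\prod_{i<m}\sigma_i(p)}\Big)^{r}\frac{G(\chi^2)}{G(\chi)^3}\cdot
 \frac{L^S(\pi,\chi,j)}{L^S(\sigma,\chi,j+\frac12)\,L^S(\chi^2,2j)} .
\]

The push-forward of the Kubota--Leopoldt pseudo-measure under $x\mapsto x^2$ has, up to sign, the value
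\[
 L(\chi^{-2},1-2j)\doteq p^{2jr}\,G(\chi^2)^{-1}L(\chi^2,2j)
\]
at $\varkappa_{j,\chi}$. Multiply $\mathcal L$ by this pseudo-measure and by the measure of Theorem \ref{thm:sympl}(ii). The inverse Euler factors at $\ell\in S$ are non-zero polynomials in $\varkappa_{j,\chi}(\ell)^{-1}$, so we may insert or remove them. We obtain a pseudo-measure whose values are $\doteq\cE_p(\pi,\chi,j)\,L(\pi,\chi,j)$. A translation by an element of $\Z_p^\times$ removes the factor $\chi(u)$, and gives $L_p(\pi)$.
\end{proof}

\appendix

\section{The local integral at $p$}

In this appendix all groups are over $\Q_p$, with $p$ odd, and $G$ and $H$ are quasi-split. In \S\ref{sec:frames} we allow $m\ge1$. We use the reduction to rank one that Kato, Murase and Sugano \cite{KMS03} applied to unramified characters.

\subsection{The open orbit}\label{sec:frames}

A function on $H$ which is left invariant under $\cN$ is a function of the isotropic frame $y=h^{-1}(e_1,\dots,e_m)$ in $W$, taken modulo unipotent changes of basis. For $G$ one has in the same way a frame $x$ in $V$, together with a framing of the plane $x^\perp/x$. Put $\Delta_0=1$, and for $1\le i\le m$ let
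\[
 \Delta_i=\langle x_1\wedge\dots\wedge x_i,\ y_1\wedge\dots\wedge y_i\rangle,\qquad
 \Delta'_i=\langle x_1\wedge\dots\wedge x_i,\ y_1\wedge\dots\wedge y_{i-1}\wedge e\rangle .
\]
Set $\kappa=\Delta_m/\Delta'_m$.

Where all these invariants are non-zero, the two flags have unique adapted bases with $\langle x_i,y_k\rangle=\delta_{ik}$ and $\langle x_i,e\rangle=1$. By Witt's theorem, $H$ acts simply transitively on this set of pairs of flags, which we call the \emph{open orbit}. Writing $n_e=\langle e,e\rangle$, we take as base point
\[
 y^0_i=e_{-i},\qquad x^0_i=e_i+\frac{e}{n_e}-\frac1{2n_e}\sum_{k=1}^me_{-k}.
\]
All the invariants equal $1$ there.

On the open orbit, the projection of $e$ to $x^\perp$ along the span of $y$ has norm $n_e$. Comparing it with the framing of $x^\perp/x$ gives an element $\varrho(x,y)\in\SO(2)$, normalised to be $1$ at the base point. It depends on $y$ only through its span. For characters $\mu$ and $\underline\eta=(\eta_1,\dots,\eta_m)$, put
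\begin{equation}\label{eq:kernel}
 \mathcal K_{\underline\eta}(x,y)=\theta(\varrho)\prod_{i=1}^m\big(\mu_i|\cdot|^{i-m-1}\big)\Big(\frac{\Delta'_i}{\Delta_{i-1}}\Big)\ \big(\eta_i|\cdot|^{i-m-1/2}\big)\Big(\frac{\Delta_i}{\Delta'_i}\Big).
\end{equation}
This kernel is $H$-invariant, and its homogeneity is dual to that of $I_G(\mu)\otimes I_H(\underline\eta)$. So on functions supported in the open orbit, any $H$-invariant form on this tensor product is a constant times integration against $\mathcal K_{\underline\eta}$. We call the constant the \emph{density} of the form.

We say that $\mu$ and $\underline\eta$ are \emph{unlinked} if no $\eta_k^{\pm1}|\cdot|^{1/2}$ equals any $\mu_i^{\pm1}$, or $\theta^{\pm1}$ when $\SO(2)$ is split.

\begin{lemma}\label{lem:open}
Suppose that $\mu$ and $\underline\eta$ are unlinked.
\begin{enumerate}[(a)]
\item A non-zero invariant form has non-zero density.
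\item There is an invariant form $\ell_{\underline\eta}$ of density one. It varies holomorphically under unramified twists of the characters.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We argue as in \cite[\S1]{MW12}. Consider any quadratic space $A$ with a non-degenerate hyperplane $A'$, and unlinked principal series of $\SO(A)$ and $\SO(A')$. We show by induction on $\dim A$ that a non-zero invariant form has full support in the product of the flag varieties. This is clear if $\dim A\le2$.

Write the first representation as $\Ind(\mu_1\otimes I_0)$, a space of sections over the quadric of isotropic lines in $A$. The lines lying in $A'$ form a closed subset. The sections over it form a representation of $\SO(A')$ induced from $\mu_1|\cdot|^{1/2}$ and a restriction of $I_0$ (or two such representations, if $\dim A'=2$). By second adjointness, this can pair non-trivially with the second principal series only if the characters are linked. So the form is non-zero on the sections supported on the complement. The complement is a single orbit, whose stabiliser is $\SO(A'')$ for a hyperplane $A''\subset A'$. By Frobenius reciprocity we obtain a non-zero invariant form for the pair $A''\subset A'$, with $I_0$ as the representation of $\SO(A'')$. It has full support by induction, and hence so does the original form.

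(b) When the exponents of all the invariants have large real part, $\mathcal K_{\underline\eta}$ extends continuously by zero and defines an invariant form. The integrals are rational functions of the unramified parameters, by Igusa's theorem. At an unlinked pole, the leading Laurent coefficient along a general line would be a non-zero invariant form of density zero. This contradicts (a).
\end{proof}

\subsection{Computing the density}

We return to the setting of Theorem \ref{thm:C}, with $\eta=\chi_p|\cdot|^{s_j}$ of conductor $p^r$, $r\ge2$. The characters $\sigma_i$ are unitary and $\eta$ is ramified. So by \eqref{eq:JS}, $\mu$ is unlinked with every Weyl conjugate of $(\eta,\sigma_1,\dots,\sigma_{m-1})$.

The function $a\mapsto B_p(av,\varphi)$ vanishes for large $|a|$. For small $|a|$ it factors through the Jacquet module of $\pi_p$, and so is $\Z_p^\times$-invariant. Hence \eqref{eq:local} is a polynomial in $p^{\pm s}$. It defines an invariant form $\cZ_p$ on $I_G(\mu)\otimes I_H(\eta,\sigma_1,\dots,\sigma_{m-1})$, which is non-zero by \eqref{eq:test}.

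\begin{theorem}\label{thm:density}
The form $(v,f)\mapsto\cZ_p(v,\cA f)$ has density
\[
 \mathcal D(j,\chi)\doteq\frac{(p^j\mu_1(p))^r}{G(\chi)}\cdot\prod_{i=1}^{m-1}\Big(\frac{\mu_{i+1}(p)}{p^{1/2}\sigma_i(p)}\Big)^r\cdot\varepsilon_V(p)^r\,\frac{G(\chi^2)}{G(\chi)^2}.
\]
\end{theorem}

\begin{proof}
\emph{The density of $\cZ_p$.} Write $I_G(\mu)=\Ind_{P_G}^G(\mu_1\otimes I_0)$. Let $w_G\in G$ exchange $f_\pm$ and act on $V_0$ as the reflection in $e$. For $v$ supported on the open cell we have
\[
 B_p(v,\varphi)=\int_{V_0}\mathsf b\big(v(w_Gn(u)),\varphi\big)\,\psi_p(-\xi(u))\,du,
\]
where $\mathsf b$ is an $M$-invariant form independent of $j$ and $\chi$. Replacing $v$ by $av$ multiplies this by $\mu_1(a)^{-1}|a|^m$ and replaces $\xi$ by $a\xi$. Put $\zeta=\chi_p\mu_1^{-1}|\cdot|^j$. If $v$ is supported where $\xi(u)\ne0$, the inner integral of \eqref{eq:local} at $h=1$ is therefore
\[
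 \Big(\int_{\Q_p^\times}\zeta(a)\psi_p(-a)\,d^\times a\Big)\int_{V_0}\mathsf b\big(v(w_Gn(u)),\varphi\big)\,\zeta(\xi(u))^{-1}\,du .
\]
The first factor is $\doteq(p^j\mu_1(p))^r/G(\chi)$. Compare the second factor with \eqref{eq:kernel} near a fixed point of the open orbit with $y_1=f_+$. Both depend on $\chi$ only through its value at a fixed element. The density of $\cZ_p$ is non-zero by Lemma \ref{lem:open}(a). It is therefore $\doteq(p^j\mu_1(p))^r/G(\chi)$.

\emph{Reduction to rank one.} Write $\cA=\cA_1\cdots\cA_m$, where $\cA_i\colon I_H(w_i\underline\eta)\to I_H(\underline\eta)$ belongs to the $i$-th simple reflection $w_i$ and $\underline\eta$ has $\eta$ in position $i$. By Lemma \ref{lem:open} there is a scalar $C_i$ with $\ell_{\underline\eta}(v,\cA_if)=C_i\,\ell_{w_i\underline\eta}(v,f)$. We claim that
\[
 C_i\doteq\int_{\Q_p}\mathcal K_{\underline\eta}\big(x^0,y(z)\big)\,dz,
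\]
defined by analytic continuation, where $y(z)$ runs over the line of integration of $\cA_i$ at $y^0$.

To see this, take $v\otimes f$ supported near the base point. The formulae below show that the support of $v\otimes\cA_if$ meets the complement of the open orbit only along disjoint smooth divisors. So $\ell_{\underline\eta}(v,\cA_if)$ is given by its defining integral as long as the exponents along these divisors have real part $>-1$. For a non-empty open set of such unramified twists, the integral over $z$ also converges at infinity. The claim follows there from Fubini's theorem, and in general by continuation.

\emph{The case $i<m$.} Here $(y_i,y_{i+1})=(e_{-i-1}+ze_{-i},\,e_{-i})$. Then $\Delta_i=z$ and $\Delta'_{i+1}=z-1$, and the other invariants are $\pm1$. So
\[
 C_i\doteq\int_{\Q_p}\big(\eta\mu_{i+1}^{-1}|\cdot|^{-1/2}\big)(z)\ \big(\mu_{i+1}\sigma_i^{-1}|\cdot|^{-1/2}\big)(z-1)\,dz .
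\]
The first character has conductor $p^r$ and the second is unramified. Hence only $z\in1+p^{r-1}\Z_p$ contributes, and the integral equals
\[
 c^r\,\frac{1-(pc)^{-1}}{1-c},\qquad c=\frac{\mu_{i+1}(p)}{p^{1/2}\sigma_i(p)}.
\]
By \eqref{eq:JS} we have $p^{-1}<|c|<1$, so $C_i\doteq c^r$.

\emph{The case $i=m$.} Here $y_m=e_m+ze_0-\frac12\langle e_0,e_0\rangle z^2e_{-m}$. Then
\[
 \Delta_m=-\frac{1-Dz^2}{2n_e},\qquad D=-n_e\langle e_0,e_0\rangle\in\Z_p^\times,\qquad\Big(\frac Dp\Big)=\varepsilon_V(p).
\]
If $D$ is a square, $\theta(\varrho)$ is an unramified character of $(1+z\sqrt D)/(1-z\sqrt D)$. Otherwise it is $1$. The shells $|z|>1$ contribute zero, because $\chi_p^2$ is ramified. On a non-zero residue class, $z\mapsto1-Dz^2$ is a measure-preserving bijection onto a residue class; these classes contribute zero because $r\ge2$. So
\[
 C_m\doteq\int_{p\Z_p}\chi_p(1-Dz^2)\,dz .
\]
The substitution $\log(1-Dz^2)=-Dz'^2$ turns this into a quadratic Gauss integral, which is $(D/p)^r$ times its value for $D=1$. For $D=1$ it is, up to the factor $\chi_p(4)$, equal to $p^{-r}$ times the Jacobi sum $G(\chi^{-1})^2/G(\chi^{-2})$. Since $G(\chi)G(\chi^{-1})=\chi(-1)p^r$, we obtain
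\[
 C_m\doteq\varepsilon_V(p)^r\,G(\chi^2)/G(\chi)^2 .
\]
Multiplying the density of $\cZ_p$ by $C_1\cdots C_m$ gives the theorem.
\end{proof}

\end{document}
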